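\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\ep{\varepsilon}
\def\vp{\varphi}

\begin{document}

\title[Sharp interface limits]{Sharp Interface Limits in Time Heterogeneous and White Noise Media of Bistable Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K57, 35B25, 60H15, 53E10}
\keywords{stochastic Allen--Cahn equation, stochastic mean curvature flow, transition front, invariance principle}

\begin{abstract}
We determine the sharp interface limit of the Allen--Cahn equation with a multiplicative noise that is white in time, constant in space, and as strong as the reaction itself. The noise is neither mollified nor small, and the reaction is arbitrary between its two stable zeros. In every dimension and past singularities, the interface follows mean curvature flow forced by the location of a one-dimensional front in the same medium. This location obeys an invariance principle with positive variance. When its drift vanishes, the solutions converge in law to the indicator of a super-level set of stochastic mean curvature flow, taken at an independent random height. The proof rests on a deterministic theorem for general time heterogeneous media.
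\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the stochastic Allen--Cahn equation
\begin{equation}\label{spde}
du^\ep=\big(\Delta u^\ep+\ep^{-2}f(u^\ep)\big)dt+\ep^{-1}\sum_{k=1}^{m}g_k(u^\ep)\circ dW^k_t,\quad x\in\R^N,\ t>0,
\end{equation}
where $N\ge2$, the $W^k$ are independent standard Brownian motions, $0$ and $1$ are stable zeros of $f$, and each $g_k$ vanishes at $0$ and $1$. The noise changes the shape of the potential and the relative depth of its wells, but does not move the wells. The sharp interface problem is to find the law of motion, as $\ep\to0$, of the boundary between the phases $u^\ep\approx0$ and $u^\ep\approx1$.

Without noise, and for wells of equal depth, the answer is motion by mean curvature, also past singularities (see \cite{BSS,ESS}). With noise, the physics literature predicts an additional white noise in the normal velocity (see \cite{KO,OJK}). Funaki \cite{Fu} proved such a law for convex curves, with an additive forcing $\ep^{-1}\dot B^\ep(t)$ in which $B^\ep$ is a smooth approximation of Brownian motion. Weber \cite{We} and Alfaro, Antonopoulou, Karali and Matano \cite{AAKM} treated all dimensions for short times. Lions and Souganidis \cite{LS} obtained the limit for all times, assuming $\ep\dot B^\ep\to0$ and $\ep\ddot B^\ep\to0$. Recently, Xu and Zhou \cite{XZ} allowed nonlinear diffusion and a space dependent forcing, locally in time. For an unmollified noise of transport type, R\"oger and Weber \cite{RW} proved tightness.

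As pointed out in \cite{LS}, an additive noise has to be mollified because it displaces the equilibria. Equation \eqref{spde} is free of this defect, but it has another difficulty. In the variables $(t/\ep^2,x/\ep)$ it becomes the same equation with $\ep=1$, so no small parameter is left. In general the transition layer is then not close to any traveling wave, and the expansion around a traveling wave used for mollified noise has no starting point. In one dimension, Tribe and Woodward \cite{TW} constructed stationary random waves for $m=1$, and Hamster and Hupkes \cite{HH} tracked fronts under small noise. To our knowledge, the limit of \eqref{spde} for general $f$ and $g_k$ has not been identified, even for short times. We identify it here for all times.

The limit is described by the level set method.

\begin{defn}
Let $u_0$ be bounded and uniformly continuous on $\R^N$, and let $\zeta\in C([0,T])$ with $\zeta(0)=0$. The {\rm level set flow driven by} $\zeta$ is the solution $w^\zeta$ of
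\begin{equation}\label{lsf}
dw=\Big(\Delta w-\frac{D^2w\,Dw\cdot Dw}{|Dw|^2}\Big)dt+|Dw|\circ d\zeta,\qquad w(0,\cdot)=u_0.
\end{equation}
\end{defn}

For $\zeta\in C^1$, this means the unique bounded, uniformly continuous viscosity solution. A nondecreasing Lipschitz function of a solution is again a solution (see \cite{Gi}). By \cite[Theorem 2.1]{LS}, the map $\zeta\mapsto w^\zeta$ extends to all continuous $\zeta$ and is continuous in the uniform norms. The level sets of $w^\zeta$ move by mean curvature plus $d\zeta$.

We begin with a deterministic time heterogeneous equation,
\begin{equation}\label{het}
u_t=\Delta u+b(t,u)|\nabla u|^2+F(t,u),\quad 0\le t\le n,
\end{equation}
where $n$ is a positive integer and solutions take values in $[0,1]$. The gradient term is included because it appears when the noise is removed from \eqref{spde} by a change of unknown. The functions $b,F$ are smooth in $u$, and they and their $u$-derivatives are piecewise H\"older continuous in $t$. Let $\Phi_{s,t}$ be the flow of $\dot a=F(t,a)$. The hypotheses involve one parameter $M\ge10$.
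\begin{itemize}
\item[(H1)] $F(t,0)=F(t,1)=0$, $|\partial_u^kF|\le M$ for $0\le k\le3$, and $|b|,|b_u|\le\frac1{10}$.
\item[(H2)] $\Phi_{s,t}'(0)\le e^{-(t-s)/M}$ and $\Phi_{s,t}'(1)\le e^{-(t-s)/M}$ whenever $t-s\ge M$.
\item[(H3)] The ODE has a solution $\theta(t)\in[e^{-M},1-e^{-M}]$ such that, whenever $t-s\ge M$ and $\eta=e^{-(t-s)/M}$,
\begin{gather*}
\Phi_{s,t}'(\theta(s))\ge1/\eta,\\
\Phi_{s,t}(a)\le\eta\ \text{ for }a\le\theta(s)-\eta,\qquad
\Phi_{s,t}(a)\ge1-\eta\ \text{ for }a\ge\theta(s)+\eta.
\end{gather*}
\end{itemize}
Thus the ODE is bistable over time intervals longer than $M$. No sign condition is placed on $F(t,\cdot)$ at any single time.

Let $U(t,x)$ solve \eqref{het} in one dimension with $U(0,x)=H(x):=(1+e^x)^{-1}$, and define $X(t)$ by $U(t,X(t))=\frac12$. As \emph{interface location function} we take the $C^1$ interpolation
\begin{equation}\label{xi}
\xi(j+s)=X(j)+(3s^2-2s^3)\big(X(j+1)-X(j)\big),\quad j=0,1,\dots,\quad s\in[0,1].
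\end{equation}
Our first result says that this one path governs the interfaces in every dimension.

\begin{thm}\label{thm-het}
There is an absolute constant $C$ with the following property. Assume {\rm(H1)--(H3)} with $n\ge2$, and set $R=M^C\log n$. Let $\eta\ge1/n$, and let $u_0:\R^N\to[0,1]$ be uniformly continuous with $|u_0(x)-u_0(y)|\le\eta$ for $|x-y|\le R$. Then the solution of \eqref{het} with initial data $u_0$ satisfies, for $R\le t\le n$,
\begin{align*}
u(t,x)&\le 1/n&&\text{if }\ w^\xi(t,x)\le\theta(0)-3\eta,\\
u(t,x)&\ge1-1/n&&\text{if }\ w^\xi(t,x)\ge\theta(0)+3\eta.
\end{align*}
\end{thm}

We next turn to \eqref{spde}, under the hypothesis
\begin{itemize}
\item[(H4)] $f,g_1,\dots,g_m\in C^\infty([0,1])$ vanish at $0$ and $1$, $f'(0)<0$, $f'(1)<0$, and $g_1(u)\ge\gamma u(1-u)$ for some $\gamma>0$.
\end{itemize}
The initial data $u_0:\R^N\to[0,1]$ is uniformly continuous and does not depend on $\ep$. We write $\omega(r)=\sup_{|x-y|\le r}|u_0(x)-u_0(y)|$.

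\begin{thm}\label{thm-main}
Assume {\rm(H4)}. There are constants $c_*\in\R$ and $\sigma>0$, and for each $\ep>0$ a random path $\xi^\ep$ and a random number $\Theta^\ep\in(0,1)$ determined by the noise, such that the following hold for every $T>0$.
\begin{itemize}
\item[\rm(1)] {\rm(Invariance principle)} As $\ep\to0$, the pair $\big(\Theta^\ep,\,\xi^\ep(t)-c_*t/\ep\big)$ converges in law in $\R\times C([0,T])$ to $(\Theta,\sigma B)$. Here $B$ is a standard Brownian motion, and $\Theta$ is independent of $B$ and has a density.

\item[\rm(2)] {\rm(Law of motion)} Let $\delta\in(0,1)$, $p>0$ and $\eta_\ep=\omega(\ep^{1-\delta})+\ep$. With probability $1-O(\ep^p)$, for all $t\in[\ep^{2-\delta},T]$ and $x\in\R^N$,
\begin{align*}
u^\ep(t,x)&\le\ep&&\text{if }\ w^{\xi^\ep}(t,x)\le\Theta^\ep-3\eta_\ep,\\
u^\ep(t,x)&\ge1-\ep&&\text{if }\ w^{\xi^\ep}(t,x)\ge\Theta^\ep+3\eta_\ep.
\end{align*}

\item[\rm(3)] {\rm(Sharp interface limit)} If $c_*=0$, then $u^\ep$ converges in law in $L^1_{\rm loc}([0,T]\times\R^N)$ to $\mathbf 1_{\{w^{\sigma B}>\Theta\}}$. One has $c_*=0$ whenever $f(1-u)=-f(u)$ and each $g_k$ is even or odd about $\frac12$.
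\end{itemize}
\end{thm}

The condition $c_*=0$ takes the place of equal depth of the wells. If it fails, (2) still describes the motion, which then has a drift of order $1/\ep$. Part (3) needs no assumption against fattening, because the level $\Theta$ is random. For $m=1$, the density of $\Theta$ is proportional to $g_1(a)^{-1}\exp(-2\int_{1/2}^af/g_1^2)$.

In the special case $f=u(1-u)(2u-1)$, $m=1$, $g_1=\lambda u(1-u)$, the one-dimensional front is the rigid profile $H(x-\lambda W^1_t)$, and $\sigma=\lambda$. In general the profile fluctuates at order one. Then $\sigma^2$ is the effective diffusivity of the front, for which we give no closed formula, and $B$ is not claimed to be a linear combination of the $W^k$. Space dependent noise is not treated here.

We now describe the method and its sources. The guiding idea comes from the work of W. Shen and Z. Shen \cite{SS} on ignition fronts in time heterogeneous media. One gives up any fixed profile, works with an exact solution that is monotone in space, and lets its interface oscillate. The solution is then controlled through three estimates: bounded interface width, uniform steepness and uniform decay. We use such a solution in place of the traveling wave in the sharp interface problem. For time periodic media, periodic waves were used to locate layers in \cite{ABC}.

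Two changes to the scheme of \cite{SS} are needed. First, the width is bounded there by using the positive speed of the front, whereas our fronts may have speed zero. We use the instability of $\theta(t)$ instead, as in \cite{Ch,Sh}, and prove steepness before width. Second, white noise satisfies no bound uniformly in time, so $M$ must grow with $n$, and all distances must be bounded polynomially in $M$. We achieve this by viewing the slope as a function of the level, a device going back to \cite{FM2} and used for random waves in \cite{TW}. The stability argument follows the pattern of Fife and McLeod \cite{FM1}. The passage to $\R^N$ is a doubled-variable form of the distance function construction of \cite{BSS,ESS}.

Section \ref{s-basic} collects comparison lemmas. Steepness, width and stability of the one-dimensional solution are proved in Sections \ref{s-steep}, \ref{s-width} and \ref{s-stab}. Theorem \ref{thm-het} is proved in Section \ref{s-het}, and Theorem \ref{thm-main} in Section \ref{s-random}.

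\section{Approximating Fronts}\label{s-basic}

Hypotheses (H1)--(H3) are in force in Sections \ref{s-basic}--\ref{s-het}. There, $C$ denotes an absolute constant and $Q$ denotes a number of the form $M^C$. Both may change from one occurrence to the next unless they carry an index. We put $\psi(a)=a(1-a)$.

We use the standard theory of \eqref{het} (see \cite{LSU}). Uniformly continuous data give unique uniformly continuous solutions, which are classical for positive times on each interval of H\"older continuity. The comparison principle holds, and monotonicity and Lipschitz continuity in $x$ are preserved. The change $u(t,x)\mapsto1-u(t,-x)$ preserves the form of the equation, the hypotheses and the function $H$. We refer to it as \emph{symmetry}.

For $s\in[0,n]$, the \emph{approximating front} $U^s$ is the one-dimensional solution on $[s,n]$ with $U^s(s,\cdot)=H$. Thus $U=U^0$. Every estimate proved below for $U$ also holds for $U^s$, since the hypotheses hold on $[s,n]$.

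\begin{lem}\label{lem-track}
Let $V$ be a one-dimensional solution with $V(s,x)\le a+e^{-(x-x_0)}$, where $a\in[0,1]$. Then
\[
V(t,x)\le\Phi_{s,t}(a)+e^{2M(t-s)-(x-x_0)},\quad t\ge s.
\]
\end{lem}

\begin{proof}
Write the right-hand side as $Z=\Phi_{s,t}(a)+E$. Where $Z\le1$ we have $E\le1$, so
\[
Z_t-Z_{xx}-b(t,Z)Z_x^2-F(t,Z)\ge\big(2M-1-\tfrac1{10}-M\big)E\ge0.
\]
Hence $\min\{Z,1\}$ is a super-solution.
\end{proof}

By this lemma and symmetry, $U^s(t,\cdot)$ has the limits $1$ and $0$ at $-\infty$ and $+\infty$. It is strictly decreasing by the strong maximum principle. So there is a unique $X^s(t)$ with $U^s(t,X^s(t))=\frac12$, and $X=X^0$.

For a function $p(t,a)$ of time and level, set
\[
\mathcal Np=p_t+Fp_a-F_ap-p^2\big(p_{aa}+(bp)_a\big).
\]

\begin{lem}\label{lem-slope}
Let $V$ be a nonincreasing one-dimensional solution with Lipschitz data at time $s$, and let $p$ be piecewise $C^1$ in $t$ and smooth in $a\in[0,1]$.
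\begin{itemize}
\item[\rm(i)] If $\mathcal Np\ge0$, then the inequality $-V_x\le p(t,V)$ persists from time $s$ on.
\item[\rm(ii)] If $\mathcal Np\le0$ wherever $p>0$, then the inequality $-V_x\ge p(t,V)$ persists from time $s$ on.
\end{itemize}
\end{lem}

\begin{proof}
The bounded function $P=-V_x\ge0$ satisfies $P_t=P_{xx}-2bPP_x+b_aP^3+F_aP$. For $Z=P-p(t,V)$ we have $P_x=Z_x-p_aP$, and therefore
\begin{align*}
Z_t-Z_{xx}+2bPZ_x&=P^2(p_{aa}+bp_a+b_aP)+F_aP-p_t-Fp_a\\
&=-\mathcal Np(t,V)+\beta Z
\end{align*}
with a bounded coefficient $\beta$. The maximum principle gives (i). It also gives (ii), because $p>0$ wherever $Z<0$.
\end{proof}

\begin{lem}\label{lem-upper}
We have $|U_x|\le M\psi(U)$. If $V$ is a nonincreasing solution with $|V_x(s,\cdot)|\le M$, then $|V_x|\le3M$ at all later times.
\end{lem}

\begin{proof}
The quotient $-F/\psi$ is the second divided difference of $F$ at $0,1,a$. So (H1) gives
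\begin{equation}\label{Fpsi}
|F|\le M\psi,\qquad|F\psi'-F_a\psi|=\psi^2|(F/\psi)_a|\le M\psi^2.
\end{equation}
Since $\psi''+(b\psi)_a\le-1$, we get $\mathcal N(M\psi)\ge(M^3-M^2)\psi^2\ge0$. As $-H'=\psi(H)$, Lemma \ref{lem-slope}(i) gives the first claim. For the second, take $p=M(2+\psi)$, for which $\mathcal Np\ge4M^3-4M^2\ge0$.
\end{proof}

\section{Uniform Steepness Estimate}\label{s-steep}

The purpose of this section is to bound the slope of $U$ from below at every level.

\begin{thm}\label{thm-steep}
The following hold for all $t\in[0,n]$.
\begin{itemize}
\item[\rm(i)] There is $\kappa=e^{-Q}\le e^{-M}$ such that $-U_x\ge\kappa$ wherever $|U-\theta(t)|\le\kappa$.
\item[\rm(ii)] For $0<\eta\le\frac12$, we have $-U_x\ge\eta^Q$ wherever $\eta\le U\le1-\eta$.
\end{itemize}
\end{thm}

The proof uses the following lemma, by which a small lower bound on the slope is transported by the ODE.

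\begin{lem}\label{lem-transport}
Let $s\le t$ and $\tau\ge\max\{1,t-s\}$. Let $\rho$ be smooth on $[0,1]$ with $|\rho|,|\rho'|,|\rho''|\le1$, and let $0<k\le e^{-C_1M\tau}$, where $C_1$ is a large absolute constant. If $-U_x\ge k\rho(U)$ at time $s$, then
\[
-U_x(t,x)\ge\tfrac k2\,\Phi_{s,t}'(a)\rho(a)\quad\text{for }a=\Phi_{s,t}^{-1}(U(t,x)).
\]
\end{lem}

\begin{proof}
Define $p^0(r,\Phi_{s,r}(a))=\Phi_{s,r}'(a)\rho(a)$ for $r\in[s,t]$. Then $p^0_r+Fp^0_a-F_ap^0=0$. By (H1), the first three derivatives of $\Phi_{s,r}$ and of its inverse are at most $e^{CM\tau}$. So $p^0$ and its first two derivatives in $a$ obey a bound of the same form. For $p=k2^{-(r-s)/\tau}p^0$ we obtain, wherever $p>0$,
\[
\mathcal Np=p\Big[-\frac{\log2}{\tau}-p\big(p_{aa}+(bp)_a\big)\Big]\le p\Big[-\frac{\log2}{\tau}+k^2e^{CM\tau}\Big]\le0.
\]
Now apply Lemma \ref{lem-slope}(ii). Where $\rho(a)\le0$ the claim is trivial.
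\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-steep}]
Apply Lemma \ref{lem-transport} with $s=0$ and $\rho=\psi/2$. Since $\Phi_{0,t}'\ge e^{-Mt}$ and $\psi(a)\ge e^{-2Mt}\psi(\Phi_{0,t}(a))$, we find
\begin{equation}\label{early}
-U_x(t,x)\ge e^{-CM(1+t)}\psi(U(t,x)).
\end{equation}

(i) By (H3), $\Phi_{s,s+2M}'(\theta(s))\ge e^2$, and $|\Phi_{s,s+2M}''|\le e^{CM^2}$. So we can fix $\mu=e^{-Q}\le\frac12e^{-M}$ such that $\Phi_{s,s+2M}'\ge2$ on $[\theta(s)-\mu,\theta(s)+\mu]$ for all $s$. Put
\[
\rho_t(a)=\tfrac14\big(\mu^2-(a-\theta(t))^2\big).
\]
We claim that, for some $k=e^{-Q}\le e^{-2C_1M^2}$,
\begin{equation}\label{bump}
-U_x(t,\cdot)\ge k\rho_t(U(t,\cdot)),\quad 0\le t\le n.
\end{equation}
For $t\le2M$ this follows from \eqref{early}, since $\psi\ge\frac14e^{-M}$ wherever $\rho_t>0$. Suppose that it holds at time $s$, and let $t=s+2M$. If $\rho_t(U(t,x))>0$, then $a=\Phi_{s,t}^{-1}(U(t,x))$ satisfies $|a-\theta(s)|\le|U(t,x)-\theta(t)|<\mu$. Hence $\rho_s(a)\ge\rho_t(U(t,x))$ and $\Phi_{s,t}'(a)\ge2$, and Lemma \ref{lem-transport} gives \eqref{bump} at time $t$. This proves the claim, and (i) follows with $\kappa=k\mu^2/8$.

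(ii) Let $\tau=M\log\frac{4}{\eta\mu}$, so that $M\le\tau\le Q|\log\eta|$. If $t<\tau$, use \eqref{early}. If $t\ge\tau$, let $s=t-\tau$. When $U(t,x)\in[\eta,1-\eta]$, (H3) shows that $a=\Phi_{s,t}^{-1}(U(t,x))$ is within $e^{-\tau/M}\le\mu/2$ of $\theta(s)$. Thus $\rho_s(a)\ge\mu^2/8$. Inequality \eqref{bump} remains true when $k$ is decreased, so Lemma \ref{lem-transport} gives $-U_x(t,x)\ge k\mu^2e^{-CM\tau}\ge\eta^Q$.
\end{proof}

\section{Bounded Interface Width}\label{s-width}

The slope in Theorem \ref{thm-steep} is exponentially small in $M$. The next theorem shows that the width is nevertheless polynomial in $M$.

\begin{thm}\label{thm-width}
For all $s,t\in[0,n]$ the following hold.
\begin{itemize}
\item[\rm(i)] {\rm(Uniform decay)} For $r\ge Q$,
\[
U(t,X(t)+r)\le e^{-r/Q},\qquad U(t,X(t)-r)\ge1-e^{-r/Q}.
\]
\item[\rm(ii)] {\rm(Finite speed)} $|X(t)-X(s)|\le Q(1+|t-s|)$. In particular, $|\xi-X|\le Q$ and $|\xi'|\le Q$.
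\end{itemize}
\end{thm}

\begin{proof}
(i) Let $\tau\ge M|\log\kappa|$. We claim that there is a point $y$ with
\begin{equation}\label{twosided}
\begin{aligned}
U(t,x)&\le2e^{-\tau/M}&&\text{for }x\ge y+4M\tau,\\
U(t,x)&\ge1-2e^{-\tau/M}&&\text{for }x\le y-4M\tau.
\end{aligned}
\end{equation}
If $t<\tau$, this holds with $y=0$ by Lemma \ref{lem-track} with $a=0$, and by symmetry. If $t\ge\tau$, let $s=t-\tau$ and define $y$ by $U(s,y)=\theta(s)$. Theorem \ref{thm-steep}(i) gives $U(s,x)\le\theta(s)-\kappa$ for $x\ge y+1$. By Lemma \ref{lem-track} and (H3),
\[
U(t,x)\le e^{-\tau/M}+e^{2M\tau-(x-y-1)}.
\]
This gives the first line of \eqref{twosided}, and the second follows by symmetry. Since $2e^{-\tau/M}<\frac12$, we have $|X(t)-y|\le4M\tau$. Taking $r=8M\tau$ proves (i).

(ii) Let $0\le t-s\le1$ and $a=\frac14e^{-M}$. By (i), $U(s,x)\le a$ for $x\ge X(s)+Q$. Since $\Phi_{s,t}(a)\le\frac14$, Lemma \ref{lem-track} gives $X(t)\le X(s)+Q$. Symmetry gives the opposite bound, and we sum over unit intervals.
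\end{proof}

\section{Stability of Approximating Fronts}\label{s-stab}

We show here that restarting the front changes its later location by an amount that does not grow with time.

\begin{thm}\label{thm-add}
For $0\le s\le t\le n$, we have $|X(t)-X(s)-X^s(t)|\le Q$.
\end{thm}

The main step is to trade a small vertical error for a small shift.

\begin{lem}\label{lem-FM}
There is $Q_1\ge6M^2$ with the following property. Let $0<q\le e^{-2Q_1}$, and let $V$ be a one-dimensional solution with $V(s,\cdot)\le U(s,\cdot)+q$. Then $V\le U+e^{Q_1}q$ for $s\le t\le\min\{s+6M,n\}$. If $s+6M\le n$, then
\[
V(s+6M,x)\le U(s+6M,x-e^{Q_1}q)+q/16.
\]
\end{lem}

\begin{proof}
For $t\in[s,s+6M]$ and $i=0,1$, put
\[
A_i(t)=\Phi_{s,t}'(i)\,e^{(t-s)/(3M)},\qquad E(t)=e^{C_2M^2(t-s)},
\]
where $C_2\ge1$ is to be chosen. Note that $A_i\le E$. Let
\[
z(t,a)=A_0(t)(1-a)+A_1(t)a+E(t)\psi(a),\qquad Z=U+qz(t,U).
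\]
Then $z(s,\cdot)\ge1$, and $z,|z_a|,|z_{aa}|\le4E$. Assume $qE\le1$. Where $Z\le1$, the chain rule and Lemma \ref{lem-upper} give
\[
Z_t-Z_{xx}-b(t,Z)Z_x^2-F(t,Z)\ge q\big[z_t+Fz_a-F_az-Mqz^2-CM^2E\psi\big],
\]
with the right-hand side evaluated at $a=U$. We have $A_i'=\big(F_a(t,i)+\frac1{3M}\big)A_i$. Also, $|F_a(t,0)-F_a(t,a)|(1-a)$ and $|F_a(t,1)-F_a(t,a)|a$ are at most $M\psi$. Together with \eqref{Fpsi}, this yields
\[
z_t+Fz_a-F_az\ge\frac z{3M}+(C_2M^2-6M)E\psi.
\]
Fix $C_2$ so large that the terms containing $E\psi$ have a nonnegative sum. If $q\le e^{-Q}$, then $qE\le1$ and $Mqz\le\frac1{3M}$. So $\min\{Z,1\}$ is a super-solution and $V\le Z$. This proves the first claim.

At $t=s+6M$, (H2) gives $A_i\le e^{-4}<\frac1{32}$. With $\eta=1/(32E(t))=e^{-Q}$, we get
\[
V\le U+\frac q{32}+\frac{q\,\psi(U)}{32\eta}.
\]
If $\psi(U(t,x))\le\eta$, we are done. Otherwise, Lemma \ref{lem-upper} shows that $\psi(U)\ge\eta/2$ on $[x-\frac1{2M},x]$, and there $-U_x\ge e^{-Q}$ by Theorem \ref{thm-steep}(ii). For $Q_1$ large, the shift $h=e^{Q_1}q$ is at most $\frac1{2M}$ and satisfies $U(t,x-h)-U(t,x)\ge q/\eta$. The second claim follows.
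\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-add}]
Let $q=e^{-2Q_1}$. By Theorem \ref{thm-width}(i),
\[
U(s,x)\le H(x-X(s)-Q)+q.
\]
Apply Lemma \ref{lem-FM} repeatedly, with translates of $U^s$ in the role of $U$. The errors are $q,q/16,q/16^2,\dots$, so the shifts add up to at most $1$. Hence
\[
U(t,x)\le U^s(t,x-X(s)-Q)+\tfrac14,\quad s\le t\le n.
\]
At $x=X(t)$ this says that $U^s(t,X(t)-X(s)-Q)\ge\frac14$. Theorem \ref{thm-width}(i) for $U^s$ then gives $X(t)-X(s)\le X^s(t)+Q$. The other inequality follows by symmetry.
\end{proof}

\section{Interfaces in Time Heterogeneous Media}\label{s-het}

This section contains the proof of Theorem \ref{thm-het}. Let $u$ solve \eqref{het} in $\R^N$. Let $Y=\xi+R$ for a constant $R$, and let $z\ge0$ be a bounded, uniformly continuous viscosity solution of the equation in \eqref{lsf} with $\zeta=\xi$. We first compare $u$ with a one-dimensional solution, evaluated at the distance to the zero set of $z$.

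\begin{lem}\label{lem-lift}
There is $\Lambda=Q$ with the following property. Let $V$ be a nonincreasing one-dimensional solution on $[s,s+\tau]$ with $|V_x(s,\cdot)|\le M$, $V(s,-\infty)=1$, and $V(s,x)=a$ for $x\ge x_0$. Let $\delta\in(0,1)$, and assume
\begin{equation}\label{far}
Y(t)\ge x_0+3+2M\tau+|\log\delta|,\quad t\in[s,s+\tau].
\end{equation}
Suppose that, for some $K>0$ and all $x,y\in\R^N$,
\begin{equation}\label{init}
u(s,x)\le V(s,Y(s)-|x-y|)+Kz(s,y).
\end{equation}
Then, for some $K'>0$, all $t\in[s,s+\tau]$ and all $x,y\in\R^N$,
\[
u(t,x)\le V(t,Y(t)-|x-y|)+2\delta e^{\Lambda(t-s)}+K'z(t,y).
\]
\end{lem}

\begin{proof}
\emph{Step 1: a barrier that is flat at the origin.} Fix a smooth nondecreasing function $\chi$ on $[0,3]$ with $\chi=1$ on $[0,1]$ and $\chi(3)=4$. With $\nu(t)=\delta e^{\Lambda(t-s)}$, set
\[
Z^1(t,r)=V(t,Y(t)-r)+2\nu(t),\qquad Z^2(t,r)=\Phi_{s,t}(a)+\nu(t)\chi(r).
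\]
By Lemma \ref{lem-upper}, $|V_x|\le3M$, and by Theorem \ref{thm-width}(ii), $|Y'|\le Q$. So we can choose $\Lambda=Q$ such that, wherever $Z^i\le1$,
\begin{equation}\label{super}
Z^i_t-Z^i_{rr}+Y'Z^i_r\ge b(t,Z^i)(Z^i_r)^2+F(t,Z^i).
\end{equation}
By Lemma \ref{lem-track} and \eqref{far},
\begin{equation}\label{flat}
\Phi_{s,t}(a)\le V(t,Y(t)-r)\le\Phi_{s,t}(a)+\delta,\quad0\le r\le3.
\end{equation}
Hence $Z^2<Z^1$ for $r\le1$, and $Z^1<Z^2$ at $r=3$. Let $Z=\min\{Z^1,Z^2\}$ for $r\le3$, and $Z=Z^1$ for $r\ge3$. Then $Z$ is continuous and
\[
V(t,Y(t)-r)\le Z(t,r)\le Z^1(t,r).
\]

\emph{Step 2: comparison.} For a large constant $L$, it suffices to show that
\[
\sup_{t,x,y}\Big\{e^{-L(t-s)}\big(u(t,x)-Z(t,|x-y|)\big)-Kz(t,y)\Big\}\le0.
\]
Suppose that the supremum is positive. Since $Z>1$ for large $r$, the distance $|x-y|$ stays bounded along a maximizing sequence. The equations for $u$ and $z$ are invariant under translations in space. After translating and passing to locally uniform limits, we may therefore assume that the supremum is attained, at $(t_*,x_*,y_*)$. By \eqref{init}, $t_*>s$. Let $r_*=|x_*-y_*|$, and let $Z^i$ be a branch equal to $Z$ at $(t_*,r_*)$. At this point $0\le Z^i<u\le1$. All time derivatives below are taken from the left.

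The function $x\mapsto u(t_*,x)-Z^i(t_*,|x-y_*|)$ has a local maximum at $x_*$, so $|\nabla u|=Z^i_r$ there. If $Z^i_r>0$, the second derivative of $u$ in the direction of $\nabla u$ is at most $Z^i_{rr}$. If $Z^i_r=0$, which includes the case $r_*=0$, then $Z^i_{rr}=0$ by monotonicity, and $D^2u\le0$.

Next, let
\[
\phi(t,y)=e^{-L(t-s)}\big(u(t,y+x_*-y_*)-Z^i(t,r_*)\big).
\]
Then $Kz-\phi$ has a local minimum at $(t_*,y_*)$ relative to $t\le t_*$, and $Kz$ is a viscosity super-solution. Recall that at a zero gradient the curvature term is replaced by the trace of the Hessian minus its largest eigenvalue. In both of the cases above, we obtain
\[
u_t-Z^i_t-L(u-Z^i)\ge\Delta u-Z^i_{rr}+Y'Z^i_r.
\]
Using \eqref{het} and \eqref{super}, we conclude that
\[
L(u-Z^i)\le\big(b(t_*,u)-b(t_*,Z^i)\big)(Z^i_r)^2+F(t_*,u)-F(t_*,Z^i)\le Q(u-Z^i).
\]
This is impossible for $L>Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-het}]
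By symmetry it is enough to prove the first bound. We may assume that $a:=\theta(0)-\eta\ge0$, since otherwise the bound is vacuous. Take
\[
z=(w^\xi-\theta(0)+3\eta)_+,\qquad q=e^{-3Q_1}/n,\qquad s_0=M\log(4/q).
\]
Then $s_0\le Q\log n$. No $Q$ below depends on $R$, so each use of \eqref{far} is justified once $R=M^C\log n$ with $C$ large. We may also assume $s_0\le R\le n$.

\emph{Step 1: generation of the interface.} Let $V(0,\cdot)$ equal $1$ on $(-\infty,0]$, equal $a$ on $[1,\infty)$, and be affine in between. We check \eqref{init} at time $0$ with $K=1/\eta$. It is trivial if $z(0,y)\ge\eta$ or $|x-y|\ge R$. In the remaining case $u_0(y)\le\theta(0)-2\eta$, so $u_0(x)\le a$.

Apply Lemma \ref{lem-lift} on $[0,s_0]$ with $\delta=\frac q4e^{-\Lambda s_0}$. Condition \eqref{far} holds because $Y\ge R-Qs_0$ on this interval. By (H3) and Lemma \ref{lem-track},
\[
V(s_0,x)\le q/4+e^{2Ms_0+1-x}.
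\]
By Theorem \ref{thm-width}, there is $h_0\le Q\log n$ with $V(s_0,x)\le U(s_0,x-h_0)+q/2$. Put
\[
s_k=s_0+6Mk,\qquad h_k=h_0+2ke^{Q_1}q,
\]
so that $h_k\le h_0+1$ while $s_k\le n$. We have proved the case $k=0$ of the following statement: for some $K_k>0$ and all $x,y$,
\begin{equation}\label{induct}
u(s_k,x)\le U\big(s_k,Y(s_k)-|x-y|-h_k\big)+q+K_kz(s_k,y).
\end{equation}

\emph{Step 2: propagation.} Assume \eqref{induct}, and let $V$ be the solution with
\[
V(s_k,x)=\min\big\{1,\ \max\{U(s_k,x-h_k),q\}+q\big\}.
\]
Then \eqref{init} holds at time $s_k$, and $|V_x(s_k,\cdot)|\le M$. By Theorem \ref{thm-width}(i), $V(s_k,x)=2q$ for $x\ge x_0:=X(s_k)+Q\log n$. On $[s_k,\min\{s_{k+1},n\}]$ we have $Y\ge X(s_k)+R-Q$. So Lemma \ref{lem-lift} applies there with $\delta=\frac q4e^{-6M\Lambda}$, and gives
\begin{equation}\label{step}
u(t,x)\le V(t,Y(t)-|x-y|)+q/2+K_{k+1}z(t,y).
\end{equation}
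Since $V(s_k,x)\le U(s_k,x-h_k)+2q$, Lemma \ref{lem-FM} shows that
\[
V(s_{k+1},x)\le U(s_{k+1},x-h_{k+1})+q/8
\]
when $s_{k+1}\le n$. Thus \eqref{induct} holds for $k+1$.

Finally, let $t\in[s_k,\min\{s_{k+1},n\}]$ and $z(t,x)=0$. Taking $y=x$ in \eqref{step} and using \eqref{flat}, we get
\[
u(t,x)\le\Phi_{s_k,t}(2q)+q\le3e^{6M^2}q\le1/n.\qedhere
\]
\end{proof}

\section{Interfaces in White Noise Media}\label{s-random}

We now assume (H4) and prove Theorem \ref{thm-main}. Constants $C$ and $c>0$ may depend on $f$ and the $g_k$. We work with the unscaled equation
\begin{equation}\label{micro}
du=(\Delta u+f(u))dt+\sum_kg_k(u)\circ dW^k_t.
\end{equation}
Let $\vp_{s,t}$ be the stochastic flow of $da=f(a)dt+\sum_kg_k(a)\circ dW^k_t$. It consists of smooth increasing diffeomorphisms of $[0,1]$ (see \cite{Ku} for the facts on flows used below). By the It\^o--Wentzell formula, $u$ solves \eqref{micro} if and only if $v=\vp_{0,t}^{-1}(u)$ solves
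\[
v_t=\Delta v+\frac{\vp_{0,t}''(v)}{\vp_{0,t}'(v)}|\nabla v|^2.
\]
This equation is uniquely solvable for almost every noise path, and we take it as the definition of the solution.

\subsection{Reduction to a Time Heterogeneous Medium}

\begin{thm}\label{thm-good}
There is a random variable $\Theta\in(0,1)$ with a density such that the following holds. For each integer $n\ge1$ and each $M\ge10$, there is an event $G(n,M)$ with
\[
\P(G(n,M)^c)\le C_pnM^{-p}\quad\text{for every }p>0.
\]
On this event there are diffeomorphisms $\Psi_t$ of $[0,1]$, with $\frac12\le\Psi_t'\le2$ and $\Psi_t={\rm id}$ at integer times, such that $u\mapsto\Psi_t^{-1}(u)$ transforms \eqref{micro} into an equation \eqref{het} satisfying {\rm(H1)--(H3)} with $\theta(0)=\Theta$.
\end{thm}

The unstable solution $\theta(t)$ is found by running the flow backward. Let $\hat\vp_{s,t}$ be the flow $\vp_{s,t}$ written in the coordinate $y=\log\frac a{1-a}$.

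\begin{lem}\label{lem-back}
For each integer $s\ge0$, the limit $\vartheta(s)=\lim_{t\to\infty}\hat\vp_{s,t}^{-1}(0)$ along integers exists almost surely. Its law has a density $\pi(y)\le Ce^{-c|y|}$ that does not depend on $s$. There is $c_1>0$ such that, for integers $s<t$ and $\tau=t-s$, we have $\hat\vp_{s,t}(\vartheta(s))=\vartheta(t)$ and
\[
\E\big[\hat\vp_{s,t}^{-1}(c_1\tau)-\hat\vp_{s,t}^{-1}(-c_1\tau)\big]\le Ce^{-c\tau},\qquad
\E\big[1/\hat\vp_{s,t}'(\vartheta(s))\big]\le Ce^{-c\tau}.
\]
\end{lem}

\begin{proof}
In the coordinate $y$, the coefficients of the flow are $\alpha=f/\psi$ and $\beta_k=g_k/\psi$. They are bounded, their derivatives tend to $0$ at $\pm\infty$, and $\beta_1\ge\gamma$. For fixed $t$, the process $\tau\mapsto\hat\vp_{t-\tau,t}^{-1}(y)$ is a diffusion with generator
\[
\mathcal L=\tfrac12\sum_k(\beta_k\partial_y)^2-\alpha\,\partial_y=:\tfrac12A\,\partial_y^2+J\,\partial_y.
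\]
Here $A\ge\gamma^2$, $J(-\infty)=-f'(0)>0$ and $J(+\infty)=f'(1)<0$. The invariant density $\pi$ is proportional to $A^{-1}\exp\int_0^y2J/A$, so $\pi+|\pi'|\le Ce^{-c|y|}$.

Fix $\lambda>0$ so small that $e^{\lambda|y|}(\pi+|\pi'|)$ is integrable and $\mathcal L\cosh\lambda y\le-c\cosh\lambda y+C$. For a uniformly elliptic diffusion, this drift condition implies exponential convergence to $\pi$ in total variation weighted by $\cosh\lambda y$ (see \cite[Theorem 6.1]{MT}). In particular, $\mu_\tau(y)=\E\,\hat\vp_{s,t}^{-1}(y)$ satisfies
\begin{equation}\label{erg}
|\mu_\tau(y)-\bar\mu|\le Ce^{\lambda|y|-c\tau},\qquad\bar\mu=\int y\,\pi(y)\,dy.
\end{equation}
Taking $c_1$ small gives the first estimate of the lemma.

The variable $y'=\hat\vp_{t,t+1}^{-1}(0)$ is independent of $\hat\vp_{s,t}$ and has all exponential moments. Since the flow is increasing,
\[
\E\big|\hat\vp_{s,t+1}^{-1}(0)-\hat\vp_{s,t}^{-1}(0)\big|=\E|\mu_\tau(y')-\mu_\tau(0)|\le Ce^{-c\tau}.
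\]
Thus $\vartheta(s)$ exists, has law $\pi$, and satisfies $\hat\vp_{s,t}(\vartheta(s))=\vartheta(t)$. Moreover, $\vartheta(t)$ depends only on the increments of the noise after time $t$, so it is independent of $\hat\vp_{s,t}$. By \eqref{erg},
\[
\E\big[(\hat\vp_{s,t}^{-1})'(\vartheta(t))\big]=\int\pi\mu_\tau'\,dy=-\int\pi'(\mu_\tau-\bar\mu)\,dy\le Ce^{-c\tau}.
\]
This is the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-good}]
We may assume that $M$ is large, taking $G(n,M)=\emptyset$ otherwise.

\emph{Step 1: the change of unknown.} Let $j=\lfloor M^{1/2}\rfloor$ and $t_i=i/j$. For $t\in[t_i,t_{i+1}]$, put
\[
\Gamma_t={\rm id}+j(t-t_i)(\vp_{t_i,t_{i+1}}-{\rm id}),\qquad\Psi_t=\vp_{t_i,t}\circ\Gamma_t^{-1}.
\]
Then $\Psi_t={\rm id}$ at each $t_i$. We have $\Psi_t^{-1}(u)=\Gamma_t\circ\vp_{0,t_i}(v)$, with $v$ as above. By the ordinary chain rule, this function solves \eqref{het} with
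\[
b=\Psi_t''/\Psi_t',\qquad F=j(\vp_{t_i,t_{i+1}}-{\rm id})\circ\Gamma_t^{-1}.
\]
The flow $\Phi_{s,t}$ of $F$ equals $\vp_{s,t}$ when $s$ and $t$ are mesh times.

The Burkholder--Davis--Gundy and Gronwall inequalities for the first four derivatives of the flow, and Sobolev embedding, give
\[
\E\sup_{t\le1/j}\|\vp_{0,t}-{\rm id}\|_{C^3}^p\le C_pj^{-p/2}.
\]
Fix a small absolute constant $\kappa_0$. Outside an event of probability at most $C_pnj^{1-p/2}$, we have $\|\vp_{t_i,t}-{\rm id}\|_{C^3}\le\kappa_0$ on every mesh interval in $[0,n]$. Then $\frac12\le\Psi_t'\le2$, $|b|,|b_u|\le\frac1{10}$, and
\begin{equation}\label{Fbound}
\|F(t,\cdot)\|_{C^3}\le CM^{1/2}\le M.
\end{equation}
This gives (H1).

\emph{Step 2: integer times.} For $i=0,1$ we have
\[
\log\vp_{s,t}'(i)=f'(i)(t-s)+\sum_kg_k'(i)(W^k_t-W^k_s).
\]
Use Gaussian tail bounds, Lemma \ref{lem-back}, Markov's inequality and a union bound. Outside an event of probability at most $Cne^{-cM^{1/2}}$, we have $|\vartheta(s)|\le M^{1/2}$ for all integers $s\in[0,n]$, and
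\[
\vp_{s,t}'(i)\le e^{-c\tau},\qquad\hat\vp_{s,t}'(\vartheta(s))\ge e^{c\tau},\qquad
\big|\hat\vp_{s,t}^{-1}([-c_1\tau,c_1\tau])\big|\le e^{-c\tau}
\]
for all integers $s,t\in[0,n]$ with $\tau=t-s\ge M/2$. The last interval contains $\vartheta(s)$, because $|\vartheta(t)|\le c_1\tau$. Let $G(n,M)$ be the event that the bounds of Steps 1 and 2 hold.

Put $\Theta=(1+e^{-\vartheta(0)})^{-1}$ and $\theta(t)=\Phi_{0,t}(\Theta)$. Since $\frac14e^{-|y|}\le da/dy\le\frac14$, at the same integer times we have
\begin{gather*}
\psi(\theta(s))\ge\tfrac14e^{-M^{1/2}},\qquad\Phi_{s,t}'(\theta(s))\ge e^{c\tau-M^{1/2}},\\
\Phi_{s,t}(a)\le e^{-c_1\tau}\ \text{ for }a\le\theta(s)-e^{-c\tau},
\end{gather*}
and the symmetric bound for $a\ge\theta(s)+e^{-c\tau}$.

\emph{Step 3: real times.} Over a time interval of length at most $1$, the flow $\Phi$ fixes $0$ and $1$, and by \eqref{Fbound} its derivative lies between $e^{-CM^{1/2}}$ and $e^{CM^{1/2}}$. So the bounds of Step 2 extend to real times with $\tau\ge M$, at the cost of factors $e^{CM^{1/2}}$. For large $M$ and $\tau\ge M$, we have $c\tau-CM^{1/2}\ge\tau/M$. This gives (H2) and (H3).
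\end{proof}

\subsection{Invariance Principle for the Interface Location}

For integers $s\le t$, consider the one-dimensional solution of \eqref{micro} that equals $H$ at time $s$. Let $D(s,t)$ be the point where it equals $\frac12$ at time $t$. This is a function of the increments of the noise on $[s,t]$, and its law depends only on $t-s$. On $G(n,M)$ we have $D(s,t)=X^s(t)$ for $t\le n$. Define $\xi$ by \eqref{xi} with $X(j)=D(0,j)$.

\begin{thm}\label{thm-clt}
There are $c_*\in\R$ and $\sigma>0$ such that, as the real parameter $\ell$ tends to infinity,
\[
\big(\Theta,\ \ell^{-1/2}(\xi(\ell t)-c_*\ell t)\big)
\]
converges in law in $\R\times C([0,T])$ to $(\Theta,\sigma B)$, with $B$ independent of $\Theta$.
\end{thm}

\begin{proof}
\emph{Step 1: moments.} Let $0\le s\le t\le n$ be integers. By Theorems \ref{thm-width}(ii), \ref{thm-add} and \ref{thm-good}, each of the two random variables in \eqref{almost} below exceeds $M^C$ in absolute value with probability at most $C_pnM^{-p}$. Integrating these tails gives
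\begin{equation}\label{almost}
\|D(0,t)-D(0,s)-D(s,t)\|_4+\Big\|\max_{j<n}|D(0,j+1)-D(0,j)|\Big\|_4\le Cn^{1/8}.
\end{equation}
Let $d(t)=\E D(0,t)$, $S(s,t)=D(s,t)-d(t-s)$ and $v(t)=\|S(0,t)\|_2$. By independence and \eqref{almost},
\[
|d(s+t)-d(s)-d(t)|+\big|v(s+t)-\sqrt{v(s)^2+v(t)^2}\big|\le C(s+t)^{1/8}.
\]
Hence $2^{-i}d(2^it)$ and $2^{-i/2}v(2^it)$ converge as $i\to\infty$. Their limits $\bar d(t)$ and $\bar v(t)$ are within $Ct^{1/8}$ of $d(t)$ and $v(t)$, and $\bar d$ and $\bar v^2$ are additive. So, for some $c_*\in\R$ and $\sigma\ge0$,
\begin{equation}\label{meanvar}
d(t)=c_*t+O(t^{1/8}),\qquad v(t)=\sigma\sqrt t+O(t^{1/8}).
\end{equation}
Let $K_i=\max_{t\le2^i}\|S(0,t)\|_4$. Split $[0,t]$ at $\lfloor t/2\rfloor$ and expand the fourth power of the sum of two independent centered variables. By \eqref{almost} and \eqref{meanvar}, $K_{i+1}\le2^{1/4}K_i+C2^{i/2}$. Therefore
\begin{equation}\label{fourth}
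\|S(0,t)\|_4\le C\sqrt t.
\end{equation}

\emph{Step 2: convergence.} Consider times $s<t$ of order at most $\ell$ on the grid of spacing $\lceil\ell^{1/4}\rceil$. By \eqref{almost}--\eqref{fourth},
\[
\|\xi(t)-\xi(s)-c_*(t-s)\|_4\le C\sqrt{t-s}.
\]
By Kolmogorov's criterion, the rescaled linear interpolations of $\xi(t)-c_*t$ on this grid are tight. By \eqref{almost}, the interpolation error is $O(\ell^{3/8})$ in $L^4$, uniformly in time. So the rescaled paths are tight.

Next let $L=\lceil\ell^{3/4}\rceil$. For $i\le T\ell/L+1$, \eqref{almost} and \eqref{meanvar} give
\[
\Big\|\xi(iL)-c_*iL-\sum_{l<i}S(lL,(l+1)L)\Big\|_4\le C\ell^{3/8}.
\]
The summands are independent, identically distributed and centered. They have variance $(\sigma^2+o(1))L$ and fourth moment $O(L^2)$. Lyapunov's central limit theorem identifies every limit point as $\sigma B$. Finally, $\Theta-\vp_{0,L}^{-1}(\frac12)\to0$ in probability, and $\vp_{0,L}$ is independent of all summands except the first, which is negligible. So $B$ is independent of $\Theta$.

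\emph{Step 3: positivity of $\sigma$.} Suppose $\sigma=0$. By \eqref{meanvar},
\[
\P\big(|D(0,n)-c_*n|>n^{1/4}\big)\to0.
\]
Let $\tilde D$ be the variable $D(0,n)$ computed with $W^1_t+n^{-1/2}t$ in place of $W^1_t$. The Cameron--Martin density of this shift on $[0,n]$ has $L^2$ norm $e^{1/2}$. By the Cauchy--Schwarz inequality, $\P(|\tilde D-c_*n|>n^{1/4})\to0$ as well.

The shift adds $n^{-1/2}g_1$ to $f$. Take $M=n^{1/8}$, so that $\P(G(n,M))\to1$. On this event, apply the change of unknown $\Psi_t^{-1}$ of the unshifted noise. The shifted equation becomes \eqref{het} with $F$ replaced by
\[
F+n^{-1/2}g_1(\Psi_t)/\Psi_t'\ \ge\ F+cn^{-1/2}\psi.
\]
Since $|U_x|\le M\psi(U)$ by Lemma \ref{lem-upper}, the function $U(t,x-cn^{-1/2}t/M)$ is a sub-solution of this equation. Hence $\tilde D\ge D(0,n)+cn^{3/8}$ on $G(n,M)$. This contradicts the two limits above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
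The function $u^\ep(\ep^2t,\ep x)$ solves \eqref{micro} with the Brownian motions $\ep^{-1}W^k_{\ep^2t}$. Let $\Theta^\ep$ and $\xi$ be the threshold and the path built from these Brownian motions, and put $\xi^\ep(t)=\ep\,\xi(t/\ep^2)$.

(1) This is Theorem \ref{thm-clt} with $\ell=\ep^{-2}$.

(2) Take $n=\lceil T\ep^{-2}\rceil$ and $M=n^\beta$, with $\beta>0$ so small that the number $R$ in Theorem \ref{thm-het} is at most $\ep^{-\delta}$ for small $\ep$. By Theorem \ref{thm-good}, $\P(G(n,M)^c)=O(\ep^p)$ for every $p$. On $G(n,M)$, apply Theorem \ref{thm-het} to $\Psi_t^{-1}(u^\ep(\ep^2t,\ep x))$, with initial data $u_0(\ep\,\cdot)$ and $\eta=\eta_\ep$. The level set flow driven by $\xi$ with this data is $w^{\xi^\ep}(\ep^2t,\ep x)$. The claim follows, since $\Psi_t$ is $2$-Lipschitz and fixes $0$ and $1$, and $2/n\le\ep$ for small $\ep$.

(3) Let $c_*=0$, and let $\mathcal K\subset[0,T]\times\R^N$ be compact. By (1) and the continuity of $\zeta\mapsto w^\zeta$, the pair $(\Theta^\ep,w^{\xi^\ep})$ converges in law to $(\Theta,w^{\sigma B})$, uniformly on $\mathcal K$. Since $\Theta$ has a density and is independent of $B$, Fubini's theorem shows that $\{w^{\sigma B}=\Theta\}$ has Lebesgue measure zero almost surely.

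By the continuous mapping theorem, $\mathbf 1_{\{w^{\xi^\ep}>\Theta^\ep\}}$ converges in law in $L^1(\mathcal K)$ to $\mathbf 1_{\{w^{\sigma B}>\Theta\}}$. For the same reason, the measure of $\mathcal K\cap\{|w^{\xi^\ep}-\Theta^\ep|\le3\eta_\ep\}$ tends to zero in probability. By (2), $u^\ep-\mathbf 1_{\{w^{\xi^\ep}>\Theta^\ep\}}\to0$ in $L^1(\mathcal K)$ in probability. This proves the convergence.

Finally, under the stated symmetry of $f$ and the $g_k$, the function $1-u(t,-x)$ solves \eqref{micro} with some of the $W^k$ replaced by $-W^k$. Since $1-H(-x)=H(x)$, the law of $D(0,t)$ is symmetric. So $c_*=0$ by \eqref{meanvar}.
\end{proof}

\end{document}
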